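\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mc}{\mathcal}
\newcommand{\mfp}{\mathfrak{p}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\hgt}{ht}

\title{Nikodym sets and local smoothing in every dimension and codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $k,n\ge1$ be arbitrary, and let $\gamma:\R\times\R^k\to\R^n$ be real analytic near the origin. We study the family of sets $S_v$ parametrized by $\gamma(v,\cdot)$, and the maximal operator
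\[
\mc M_{\gamma,\epsilon}f(x):=\sup_{|v|\le\epsilon}\int_{|\theta|\le\epsilon}|f(x+\gamma(v,\theta))|\,d\theta .
\]
\begin{enumerate}
\item We determine which families admit Nikodym sets. Either the affine hull of $S_v$ moves with $v$, or a linear projection to some $\R^m$ turns $S_v$ into a moving curve whose $(m-1)$-fold sum moves only by translation.
\item For every other family, local smoothing holds away from a discrete set of $v$: the maximal operator gains a power of the frequency on $L^p$ for large $p$.
\item $\mc M_{\gamma,\epsilon}$ is bounded on $L^p(\R^n)$ for some $p<\infty$ and $\epsilon>0$ if and only if neither $\gamma$ nor one explicit rescaling limit of $\gamma$ admits Nikodym sets.
\end{enumerate}
For plane curves this dichotomy is due to Chen and Guo. In every dimension $n\ge3$ there are obstructions that no planar projection detects. The proof rests on an inverse theorem for flat decoupling and on an algebraic study of the lines that it produces.
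\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $J\subset\R$ be an open interval, let $U\subset\R^k$ be an open ball, and let $\gamma:J\times U\to\R^n$ be real analytic. We regard $S_v:=\gamma(v,U)$ as a one-parameter family of submanifolds, possibly singular. For $a\in C_c^\infty(J\times U)$, put
\begin{equation}
T_\gamma f(x,v):=\int f(x+\gamma(v,\theta))\,a(v,\theta)\,d\theta .
\end{equation}
A Borel null set $E\subset\R^n$ is a \underline{$\gamma$-Nikodym set} if
\[
\big\{x\in\R^n:\ |\{\theta\in U: x+\gamma(v,\theta)\in E\}|>0\text{ for some }v\in J\big\}
\]
is not a null set. A Nikodym set rules out $L^p$ bounds for the maximal operator for all $p<\infty$. Chen and Guo \cite{CG24} discovered that for plane curves this is, up to rescaling, the only obstruction. We prove that the same is true for all $k$ and $n$, and we find the families for which the obstruction occurs.

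By Fubini's theorem we may replace $\R^n$ by the affine hull of the image of $\gamma$. We therefore always assume that
\begin{equation}\label{full}
\gamma(J\times U)\text{ is not contained in a hyperplane.}
\end{equation}
Let $J_0$ be the set of $v\in J$ for which $S_v$ is not contained in a hyperplane. By analyticity, either $J_0$ is empty or $J\setminus J_0$ is discrete.

\subsection{Degenerate families}

\begin{definition}\label{def:deg}
We say that $\gamma$ is degenerate if one of the following holds.
\begin{enumerate}
\item[(a)] Every $S_v$ is contained in a hyperplane.
\item[(b)] There are $m\ge2$, a linear surjection $\Pi:\R^n\to\R^m$, an open interval $J'\subset J$ and an analytic map $c:J'\to\R^m$ such that the differential of $\Pi\gamma$ has rank at least two at some point of $J\times U$, while the image of the map
\begin{equation}\label{Phi}
\Phi(v,\theta_1,\dots,\theta_{m-1}):=\Pi\gamma(v,\theta_1)+\dots+\Pi\gamma(v,\theta_{m-1})-c(v),
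\end{equation}
defined on $J'\times U^{m-1}$, has measure zero in $\R^m$.
\end{enumerate}
\end{definition}

The last condition says that $\Phi$ is nowhere a submersion, so it is an identity between analytic functions. If (a) fails, it forces $\Pi S_v$ to be a curve (Lemma \ref{lem:linear}). The rank condition then says that this curve moves, and \eqref{Phi} says that the hypersurface $\Pi S_v+\dots+\Pi S_v$ moves only by translation. Linear images of a non-degenerate family, and its restrictions to smaller $J$ and $U$, are again non-degenerate.

Let $P_\lambda$ be a Littlewood--Paley projection to frequencies $\lambda/2\le|\xi|\le2\lambda$.

\begin{theorem}\label{thm:main}
Let $\gamma:J\times U\to\R^n$ be analytic and satisfy \eqref{full}.
\begin{enumerate}
\item[(1)] If $\gamma$ is degenerate, then there is a compact $\gamma$-Nikodym set. This remains true after restricting $\gamma$ to any smaller $J$ and $U$.
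\item[(2)] If $\gamma$ is not degenerate, then there is no $\gamma$-Nikodym set. For every $a\in C_c^\infty(J_0\times U)$ there are $p<\infty$ and $\eta>0$ such that
\begin{equation}\label{decay}
\Big\|\sup_v|T_\gamma P_\lambda f(\cdot,v)|\Big\|_{L^p(\R^n)}\lesssim\lambda^{-\eta}\|f\|_{L^p(\R^n)},\qquad\lambda\ge1 .
\end{equation}
\end{enumerate}
\end{theorem}

Estimate \eqref{decay} is the form of local smoothing that maximal operators require. It is called high frequency decay in \cite{Zah23}.

Condition (b) with $m=2$ describes the translates of one plane curve. The cases $m\ge3$ have no planar counterpart. For example, when $n\ge3$ the curves
\begin{equation}\label{polyex}
\gamma(v,\theta)=(\theta,\theta^2,\dots,\theta^{n-1},\theta^N+v\theta),\qquad N\ge n,
\end{equation}
admit Nikodym sets exactly when $N=n$, although none of their projections to a plane ever does. See Section \ref{sec:ex}.

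\subsection{Principal parts}

Near a point of $J\setminus J_0$ the maximal operator may be unbounded even though there are no Nikodym sets. One further family accounts for this completely. Suppose that $\gamma$ is defined near the origin, and translate so that $\gamma(0,0)=0$. The spaces
\[
\{\xi\in\R^n:\ \xi\cdot\gamma(v,\theta)\text{ is divisible by }v^{\mfp}\},\qquad\mfp=0,1,2,\dots
\]
decrease to $\{0\}$. In coordinates adapted to this flag,
\begin{equation}\label{normal}
\gamma(v,\theta)=\delta_v\widetilde\gamma(v,\theta),\qquad\delta_v:=\operatorname{diag}(v^{\mfp_1},\dots,v^{\mfp_n}),
\end{equation}
where $\widetilde\gamma$ is analytic, and for each $\mfp$ the functions $\widetilde\gamma_i(0,\cdot)$ with $\mfp_i=\mfp$ are linearly independent. The \underline{principal part} of $\gamma$ is
\begin{equation}
\gamma_0(v,\theta):=\delta_v\widetilde\gamma(0,\theta),\qquad v>0 .
\end{equation}
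It is unique up to a linear isomorphism. Separating the powers of $v$ and using $\gamma(0,0)=0$, one sees that it satisfies \eqref{full}.

\begin{theorem}\label{thm:max}
Let $\gamma$ be analytic near the origin, satisfy \eqref{full}, and vanish at the origin. The following are equivalent.
\begin{enumerate}
\item[(1)] $\mc M_{\gamma,\epsilon}$ is bounded on $L^p(\R^n)$ for some $\epsilon>0$ and some $p<\infty$.
\item[(2)] Neither $\gamma$ nor $\gamma_0$ admits a Nikodym set.
\item[(3)] Neither $\gamma$ nor $\gamma_0$ is degenerate.
\end{enumerate}
\end{theorem}

For many submanifolds, the way in which they are deformed is irrelevant.

\begin{corollary}\label{cor}
Let $n\ge2$, and suppose that every linear projection of $S_0$ onto a plane has interior points. Then for every analytic deformation $\gamma$ of $S_0$, the operator $\mc M_{\gamma,\epsilon}$ is bounded on $L^p(\R^n)$ for some $\epsilon>0$ and some $p<\infty$.
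\end{corollary}

We next describe earlier work. Bourgain \cite{Bou86} and Marstrand \cite{Mar87} showed that there are no Nikodym sets for concentric circles, and Bourgain proved the circular maximal theorem. Sogge \cite{Sog91} and Mockenhaupt, Seeger and Sogge \cite{MSS92} connected it with cinematic curvature and local smoothing. Chen and Guo \cite{CG24} proved Theorem \ref{thm:max} for $\gamma(v,\theta)=(\theta,g(v,\theta))$ in $\R^2$, using the Nikodym sets of Chang and Cs\"ornyei \cite{CC19}. They also computed the critical exponent. We do not determine the critical exponent in higher dimensions.

Plane curves depending on several parameters were studied by Zahl \cite{Zah23}. Recently Chang, Chen, Guo, Shen, Yang and Zahl \cite{CCG+26} characterized the analytic families of plane curves that admit Nikodym sets, allowing several parameters and variable coefficients. Their answer is in terms of curve reuse: the same curve must serve many points $x$. Example \eqref{polyex} shows that a different mechanism exists in higher dimensions, since there the curves $x+S_v$ are all distinct. They also conjecture that, in the plane, a maximal operator is unbounded only if the family or a rescaling limit of it admits Nikodym sets. Theorem \ref{thm:max} proves the corresponding statement for translation-invariant one-parameter families in every dimension and codimension.

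In higher codimension, the results known to us mainly concern dilations $S_v=vS$ of a fixed curve. For these we refer to Pramanik and Seeger \cite{PS07}, Beltran, Guo, Hickman and Seeger \cite{BGHS}, Ko, Lee and Oh \cite{KLO22,KLO23}, Gan, Maldague and Oh \cite{GMO}, and Gan, Oh and Shin \cite{GOS}, who reach the sharp range $p>n$. Dilations of degenerate hypersurfaces are treated by Oh \cite{Oh25}.

Dilations preserve the tangent directions of a curve, and so the associated cone of space-time frequencies has one non-vanishing principal curvature. For a general family of space curves the cone has two, of opposite signs. Decoupling then gives exactly the $1/p$ derivatives that Sobolev embedding consumes. The same borderline appears for variable Schr\"odinger propagators in \cite{CGG+24}. By \eqref{polyex}, it cannot always be crossed.

Our argument has three steps. First, Theorem \ref{thm:inv} shows that flat decoupling can be nearly sharp only if the Fourier support contains a line transverse to the pieces. No curvature is assumed. Its proof uses the broad--narrow method of Bourgain and Guth \cite{BG11}, and a variant of the multilinear restriction estimate of Bennett, Carbery and Tao \cite{BCT06}, which we prove along the lines of Guth \cite{Gut15}. Second, we alternate this theorem with an $L^2$ argument. If \eqref{decay} fails, this produces one set of frequencies that is ruled by such lines for every $v$. Third, we show by algebraic geometry that such a set forces (b). Hypersurfaces that are sums of curves in several ways go back to Lie, see \cite{ACSS,PP}. The trace argument at the end of Section \ref{sec:alg} is borrowed from that theory, where it takes the form of Abel's theorem.

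\bigskip

\noindent{\bf Notation.}
\begin{enumerate}
\item We write $\spec F$ for the support of $\widehat F$, and $Z^\varepsilon$ for the closed $\varepsilon$-neighborhood of a set $Z$. Implicit constants may depend on $\gamma$, $a$ and $p$.
\item We often argue along a sequence of scales $R\to\infty$, suppress the index, and pass to subsequences. Then $A=R^{o(1)}$ means $\log A/\log R\to0$. If $2\le A=R^{o(1)}$, there is $M$ with $A=M^{o(1)}$ and $M=R^{o(1)}$: take $\log M=(\log A\log R)^{1/2}$.
\item Definable means definable in the o-minimal structure $\R_{\mathrm{an}}$, that is, globally subanalytic. We use the following facts from \cite{DM96}. Definable sets and maps admit analytic cell decompositions. Definable choice holds. The members of a definable family have a bounded number of connected components. If $V\ne\emptyset$, then $\dim(\overline V\setminus V)<\dim V$. A positive definable function $\varepsilon(\delta)$ satisfies $\varepsilon(\delta)>\delta^C$ for some $C$ and all small $\delta>0$.
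\item In each dimension we fix a Schwartz function $\phi\ge0$ with spectrum in the unit ball and $\phi\ge1$ on the unit ball. Put $\phi_{u,r}:=\phi((\cdot-u)/r)$. If $g\ge0$, $0<|K|<\infty$ and $\int g\le A|K|$, then for every $r$ there is $u\in K$ such that
\begin{equation}\label{localize}
\int\phi_{u,r}^2\,g\lesssim A\,|K\cap B(u,r)|,\qquad|K\cap B(u,r)|>0 .
\end{equation}
This follows by summing over a maximal $r$-separated subset of $K$.
\item The function $\chi\in C_c^\infty([-2,2])$ equals one on $[-1,1]$.
\end{enumerate}

\section{Degenerate families and Nikodym sets}\label{sec:nik}

In this section we prove part (1) of Theorem \ref{thm:main}.

\subsection{Degenerate families}

\begin{lemma}\label{lem:linear}
Suppose that (b) holds and (a) fails. Put $\sigma:=\Pi\gamma$. Then $D_\theta\sigma$ has rank at most one everywhere, and $J'$ can be chosen inside any subinterval of $J$.
\end{lemma}

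\begin{proof}[Proof of Lemma \ref{lem:linear}]
For $v\in J_0$, the vectors $D_\theta\sigma(v,\theta)\alpha$ with $\theta\in U$ and $\alpha\in\R^k$ span $\R^m$. Suppose that $D_\theta\sigma(v,\theta_1)$ has rank at least two for some $v\in J'\cap J_0$. We can then choose $\theta_2,\dots,\theta_{m-1}$ one after another so that $\Phi$ is a submersion, which is impossible. By analyticity the rank is at most one everywhere.

Given this, $\Phi$ is nowhere a submersion if and only if $u=c'(v)$ solves
\begin{equation}\label{det}
\det\Big(D_\theta\sigma(v,\theta_1)\alpha_1,\ \dots,\ D_\theta\sigma(v,\theta_{m-1})\alpha_{m-1},\ \sum_{j=1}^{m-1}\sigma_v(v,\theta_j)-u\Big)=0
\end{equation}
for all $\theta_j$ and $\alpha_j$. This is a linear system for $u$ with coefficients analytic in $v$. Its rank and the rank of the augmented system are constant off a discrete set. Since it is solvable on an interval, it has an analytic solution near every $v$ outside that discrete set.
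\end{proof}

\begin{lemma}\label{lem:integral}
Let $\gamma$ be degenerate. There are $x_0\in\R^n$, $w_0\in\R$, $\theta_0\in U$ and smooth real-valued functions $v(x,w)$, $\Psi(z,w)$, $\Psi^*(x,w)$ such that
\begin{equation}\label{integral}
\Psi\big(x+\gamma(v(x,w),\theta),w\big)=\Psi^*(x,w)
\end{equation}
for $(x,w,\theta)$ near $(x_0,w_0,\theta_0)$. Moreover, at $z_0:=x_0+\gamma(v(x_0,w_0),\theta_0)$,
\begin{equation}\label{slopes}
\nabla_z\Psi(z_0,w_0)\ne0,\qquad\partial_w\Psi(z_0,w_0)\ne\partial_w\Psi^*(x_0,w_0).
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:integral}]
Suppose first that (a) holds. Over a suitable interval, the spaces $\{(\xi,b):\xi\cdot\gamma(v,\cdot)\equiv b\}$ form a non-zero analytic vector bundle. If every section satisfied $\xi(v)\cdot\gamma_v\equiv0$, then the derivative of every section would be a section. The bundle would be constant, against \eqref{full}. So some section has $\xi(w_0)\cdot\gamma_v(w_0,\theta_0)\ne0$. Take
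\[
v=w,\qquad\Psi=\xi(w)\cdot z,\qquad\Psi^*=\xi(w)\cdot x+b(w).
\]
The two slopes in \eqref{slopes} differ by $\xi\cdot\gamma_v$.

Now suppose that (b) holds and (a) fails. Choose $(v_0,\theta_0)$ with $v_0\in J'\cap J_0$ at which $D\sigma$ has rank two. Let $t_1$ span the image of $D_\theta\sigma(v_0,\theta_0)$. Choose vectors $t_j=D_\theta\sigma(v_0,\theta_j)\alpha_j$, $2\le j\le m-1$, so that
\begin{equation}\label{basis}
t_1,\ \dots,\ t_{m-1},\ \sigma_v(v_0,\theta_0)\quad\text{is a basis of }\R^m .
\end{equation}
Near $(v_0,\theta_0,\theta_2,\dots,\theta_{m-1})$ the map $\Phi$ has constant rank $m-1$. Its image is a hypersurface $H$, whose tangent space at the base point is spanned by the $t_j$ and contains $\partial_v\Phi$. Consider
\[
\Phi^*(v,s_2,\dots,s_{m-1}):=\sum_{j\ge2}\sigma(v,\theta_j+s_j\alpha_j)-c(v).
\]
At $(v_0,0)$ its partial derivatives are $\partial_v\Phi-\sigma_v(v_0,\theta_0)$ and $t_2,\dots,t_{m-1}$. By \eqref{basis}, it parametrizes a hypersurface $H^*$ whose tangent space differs from that of $H$. By construction, $\Phi^*(v,s)+\sigma(v,\theta)\in H$ for $\theta$ near $\theta_0$.

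Choose $e_1$ transverse to both tangent spaces, and $e_2$ tangent to $H$ but not to $H^*$. Take $w_0=0$ and $\Pi x_0=\Phi^*(v_0,0)$. Define $\Psi$, $\Psi^*$ and $v$ implicitly by
\[
\Pi z\in H+\Psi e_1+we_2,\qquad\Pi x=\Phi^*(v,s)+\Psi^*e_1+we_2 .
\]
Then \eqref{integral} holds, and $\partial_w\Psi=0\ne\partial_w\Psi^*$ at the base points.
\end{proof}

\subsection{Nikodym sets}

The next lemma is a version of the classical Venetian blind construction, compare \cite{Fal86,CC19}.

\begin{lemma}\label{lem:blind}
There is a compact set $K\subset\R^2$ with the following two properties. It meets the graph of every $\frac12$-Lipschitz function $\psi:\R\to\R$ with $|\psi(0)|\le1$. If $g$ is a $C^2$ function near $K$ with $|\partial_2g|\le|\partial_1g|$, then $g(K)$ has measure zero.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:blind}]
A screen of type $\alpha\in[-1,1]$ is a finite collection of closed segments parallel to $(\alpha,1)$ whose union meets all the graphs in question. The segment from $(-2,-2)$ to $(2,2)$ is one. The height $\hgt(s)$ of a segment is the length of its projection to the second axis.

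We turn a screen of type $\alpha$ into one of type $\alpha'$ as follows. Cut it into short segments. Replace each by the concentric segment of type $\alpha'$ whose height is $1+|\alpha-\alpha'|$ times as large. The result is a screen. Indeed, if a graph meets the two lines at heights $y$ and $y'$ above their common center, then $|y'-y|\le\frac12|\alpha'y'-\alpha y|$, and hence $|y'-y|\le|\alpha-\alpha'||y|$.

We proceed in rounds. Round $j$ starts from a screen of type $\pm1$ and total height $H$. Choose an integer $N\ge j(1+H)$, and cut the screen into initial segments of length at most $1/N$. Then turn it $N$ times, by $2/N$ each time, to reach type $\mp1$. At every turn we cut so finely that all later descendants of a segment $s$ of round $j$ stay within distance $\hgt(s)/N$ of $s$. Let $K$ be the Hausdorff limit of the screens. By compactness it meets every graph.

Let $g$ be given, let $j$ be large, and let $s_0$ be an initial segment of round $j$. At some stage of this round, the type $\alpha$ satisfies $|(\alpha,1)\cdot\nabla g|\lesssim_g1/N$ on the $O(1/N)$-neighborhood of $s_0$. The descendants $s$ of $s_0$ at that stage have total height at most $e^2\hgt(s_0)$. The $\hgt(s)/N$-neighborhood of each is mapped by $g$ into an interval of length $O_g(\hgt(s)/N)$. Summing over $s$ and $s_0$ gives $|g(K)|\lesssim_gH/N\le1/j$.
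\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, part (1)]
By Lemma \ref{lem:linear}, degeneracy survives restriction to smaller $J$ and $U$. Apply Lemma \ref{lem:integral}. The graphs of $\Psi(z_0,\cdot)$ and $\Psi^*(x_0,\cdot)$ cross transversally above $w_0$. Choose affine coordinates centered at the crossing in which the first graph has a vertical tangent and the second a horizontal one. In these coordinates let $K'$ be a small dilate of the set from Lemma \ref{lem:blind}. Let $E$ be the compact set of all $z$ in a small closed ball about $z_0$ for which the graph of $\Psi(z,\cdot)$ meets $K'$.

Suppose for definiteness that $\partial_{z_1}\Psi\ne0$, and fix $z_2,\dots,z_n$. The graphs of $\Psi(z,\cdot)$ are then the level sets $\{g=z_1\}$ of a function $g$ to which Lemma \ref{lem:blind} applies. By Fubini's theorem, $|E|=0$. For $x$ near $x_0$, the graph of $\Psi^*(x,\cdot)$ meets $K'$, say above $w$. By \eqref{integral}, $x+\gamma(v(x,w),\theta)\in E$ for all $\theta$ near $\theta_0$.
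\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Plane curves}

Let $\gamma=(\theta,g(v,\theta))$. Condition (a) describes a moving line, and (b) describes a curve moving by translation. Suppose that $g(0,\cdot)$ is linear. After a shear, $g=v^{\mfp}g_0(\theta)+O(v^{\mfp+1})$ with $\mfp\ge1$, and $\gamma_0=(\theta,v^{\mfp}g_0(\theta))$. This family is degenerate exactly when $g_0$ is affine or of the form $c_1e^{c_2\theta}+c_3$. If $g(0,\cdot)$ is not linear, then $\gamma_0$ does not depend on $v$ and is not degenerate. Thus the failure of (3) in Theorem \ref{thm:max} is the strongly degenerate condition of \cite{CG24}.

\subsection{Polynomial curves}

Consider \eqref{polyex} with $N=n\ge3$. Let $p_j$ be the $j$-th power sum of $\theta_1,\dots,\theta_{n-1}$. The $n$-th elementary symmetric function of these variables vanishes. Newton's identities therefore give a polynomial $Q$ with
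\[
p_n=\tfrac n{n-1}\,p_1p_{n-1}+Q(p_1,\dots,p_{n-2}).
\]
Hence the $(n-1)$-fold sum of $S_v$ lies on the hypersurface
\[
x_n=\tfrac n{n-1}\,x_1\big(x_{n-1}+\tfrac{n-1}n\,v\big)+Q(x_1,\dots,x_{n-2}),
\]
which moves by translation. So (b) holds with $m=n$. For $n=3$ this is Cayley's ruled cubic.

Next let $N\ge n\ge3$, and suppose that (b) holds with some $m$. For generic $v\in J'$ choose vectors as in \eqref{basis}, and project along $t_2,\dots,t_{m-1}$. In suitable coordinates, the resulting family of plane curves has $\theta$-derivative $(P+v,q)$ and $v$-derivative $(\theta,0)$. Here $P$ and $q\ne0$ are polynomials with $\deg P=N-1$ and $\deg q\le n-2$. Equation \eqref{det} becomes
\[
(\theta-u_1)\,q(\theta)+u_2\,(P(\theta)+v)=0
\]
for some constants $u_1,u_2$. This forces $N=n$ and $\deg q=n-2\ge1$, and $q$ must divide $P+v$. If $m=2$, then $P$ and $q$ do not depend on $v$, and this is impossible. We have proved the assertions made about \eqref{polyex}.

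\subsection{Logarithms of lines}

Let $n\ge2$. Let $a_0(v),\dots,a_n(v)$ be positive analytic functions with pairwise distinct values. For $\theta>0$ put
\[
\gamma_j(v,\theta):=\log\frac{\theta+a_j(v)}{\theta+a_0(v)},\qquad1\le j\le n .
\]
The polynomial $q(t)=\prod_{i=1}^{n-1}(\theta_i+t)$ has degree $n-1$, so its divided difference $\sum_jq(a_j)/\prod_{l\ne j}(a_j-a_l)$ vanishes. Hence the $(n-1)$-fold sum of $S_v$ lies on a translate of a fixed hypersurface $\pm e^{x_1}\pm\dots\pm e^{x_n}=1$. Every such family is degenerate, provided that the curve moves at all.

\section{An inverse theorem for flat decoupling}\label{sec:inv}

This section does not involve $\gamma$. Let $\pi:\R\times\R^N\to\R^N$ be the projection. A \underline{$\delta$-chord} of a set $\Gamma\subset\R\times\R^N$ is a pair of points $(\theta,\zeta),(\theta',\zeta')\in\Gamma$ such that
\[
|\theta-\theta'|\ge\delta,\qquad\zeta+t(\zeta'-\zeta)\in\pi(\Gamma)\ \text{ for }0\le t\le\delta .
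\]

\begin{theorem}\label{thm:inv}
Fix a definable family of uniformly bounded subsets of $\R\times\R^N$. For $R$ in a sequence tending to infinity, let $\Gamma$ belong to this family and let $2\le A=R^{o(1)}$. Let $F=\sum_iF_i$ be a finite sum of functions in $L^2(\R^N)$, with labels $\theta_i\in\R$. Write $F_I:=\sum_{\theta_i\in I}F_i$, and assume that
\begin{enumerate}
\item[(i)] $\{\theta_i\}\times\spec F_i\subset\Gamma^{1/R}$ for every $i$;
\item[(ii)] $\|F_I\|_\infty\le A|I|$ for every interval $I$ with $|I|\ge1/R$;
\item[(iii)] $0<\|F\|_2^2\le A\,|\{|F|\ge1\}|$.
\end{enumerate}
Then along a subsequence there is $L\le R$, with $A=L^{o(1)}$, such that $\Gamma^{1/L}$ has an $L^{-o(1)}$-chord.
\end{theorem}

Conditions (ii) and (iii) say that the pieces add up with almost no cancellation, on a set that carries a large part of the $L^2$ norm. For orthogonal pieces, this is what it means for flat decoupling to be nearly sharp. The plan is to show that a thin spectrum forces this set to fill translates of a subspace. We then divide by the subspace and repeat.

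\subsection{Thin spectra}

In this subsection, functions take values in a space $L^2(d\omega)$. We write $|G|$ for the pointwise norm and $G_\omega$ for the scalar components.

\begin{lemma}\label{lem:multi}
Let $e\ge1$ and $2\le r\le L$. Let $H_1,\dots,H_e$ be square integrable on $\R^e$, with spectra in $B(0,C_0)$. Suppose that for all $j$ and $\omega$, all $1\le\rho\le L/r$, and every cube of side $1/\rho$, the $j$-th coordinates of the points of $\spec H_{j,\omega}$ in that cube are covered by $C_0$ intervals of length $1/(r\rho)$. Then
\[
\Big\|\prod_{j=1}^e|H_j|^2\Big\|_{L^{1/(e-1)}}\le C^{\log L/\log r}\prod_{j=1}^e\frac rL\,\|H_j\|_2^2,\qquad C=C(e,C_0).
\]
For $e=1$ the norm on the left is the $L^\infty$ norm.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:multi}]
Let $\mc P_\rho$ be the product of $e$ one-dimensional Poisson kernels at scale $\rho$. Let $\mc P_{\rho,j}$ be the same product with scale $r\rho$ in the $j$-th variable. Put $g_{j,\rho}:=|H_j|^2*\mc P_\rho$.

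Take a smooth partition of unity in frequency by translates of one bump function, adapted to boxes $\kappa$ with $j$-th side $1/(r\rho)$ and other sides $1/\rho$. Let $H_{j,\kappa}$ be the corresponding pieces of $H_j$. Each scalar component involves only $O(1)$ boxes in each cube of side $1/\rho$. Local orthogonality therefore gives
\[
g_{j,\rho}\lesssim\sum_\kappa|H_{j,\kappa}|^2*\mc P_\rho .
\]
Since the boxes are equally spaced, Bessel's inequality gives the pointwise bound $\sum_\kappa|H_{j,\kappa}|^2\lesssim|H_j|^2*\mc P_{\rho,j}$. Hence $g_{j,\rho}\lesssim|H_j|^2*\mc P_{\rho,j}$.

On a cube of side $r\rho$, this last function is comparable to a function independent of $x_j$. Its average over the cube is $O(g_{j,r\rho}(x))$ for every $x$ in the cube. The Loomis--Whitney inequality on each cube yields
\[
\Big\|\prod_jg_{j,\rho}\Big\|_{1/(e-1)}\le C\Big\|\prod_jg_{j,r\rho}\Big\|_{1/(e-1)} .
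\]
For $e=1$ this is immediate. Start from $|H_j|^2\lesssim g_{j,1}$ and iterate until $\rho>L/r$. Then use H\"older's inequality and Young's inequality $\|g_{j,\rho}\|_{e/(e-1)}\lesssim\rho^{-1}\|H_j\|_2^2$.
\end{proof}

An \underline{$L$-cutoff} at $u_0\in\R^d$ is a function $\psi$ with $\spec\psi\subset B(0,C/L)$ and $|\psi(u)|\le C(1+|u-u_0|/L)^{-d-1}$. Here and below, $C$ stays bounded along the sequence.

\begin{lemma}\label{lem:sat}
Let $d\ge1$, $M\to\infty$ and $2\le A=M^{o(1)}$. Let the sets $Z_\omega\subset\R^d$ belong to a fixed definable family of uniformly bounded sets of dimension less than $d$, and depend definably on $\omega$. Suppose that
\[
\spec G_\omega\subset Z_\omega^{1/M},\qquad|G|\ge1\text{ on }K,\qquad0<\|F\|_2^2+\|G\|_2^2\le A|K|<\infty .
\]
Then along a subsequence there are $L\le M$ with $A=L^{o(1)}$, an $L$-cutoff $\psi$ at some point $u_0$, a set $K'\subset K\cap B(u_0,L)$ of positive measure, and a subspace $W'$ of dimension $e\ge1$, with the following properties. We have $\psi\ge1$ on $K'$ and $\|\psi F\|_2^2\le L^{o(1)}|K'|$. Every translate of $W'$ that meets $K'$ does so in a set of $e$-dimensional measure at least $L^{e-o(1)}$.
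\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:sat}]
Decompose the family into cells, and choose definably a unit vector $\nu(\zeta)$ normal to the cell of $Z_\omega$ through $\zeta$. Every definable curve in $Z_\omega$ is orthogonal to $\nu$ at all but finitely many points.

By a state we mean the following data along a subsequence:
\begin{itemize}
\item a scale $L\le M$ and a number $A'$ with $A\le A'=L^{o(1)}$;
\item an $L$-cutoff $\psi$ at a point $u_0$, and a set $K'\subset K\cap B(u_0,L)$ of positive measure on which $\psi\ge1$;
\item a function $G'$ with $|G'|\ge1$ on $K'$ and $\|\psi F\|_2^2+\|G'\|_2^2\le A'|K'|$;
\item a subspace $W'$ such that $\spec G'_\omega$ lies within $C/L$ of
\[
Z'_\omega:=\{\zeta\in Z_\omega:\operatorname{dist}(\nu(\zeta),W')\le C/L\}.
\]
\end{itemize}
By \eqref{localize}, there is a state with $L=M$ and $W'=\R^d$. Take a state for which $e=\dim W'$ is minimal. Since $G'\ne0$, we have $e\ge1$.

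Choose $r$ with $A'=r^{o(1)}$ and $r=L^{o(1)}$. Take an $r^{-d-1}$-net in the unit sphere of $W'$; it has $O(r^{d^2-1})$ elements $\mathbf n$. By sharp frequency cutoffs, write $G'=\sum_{\mathbf n}G^{\mathbf n}$, where $\spec G^{\mathbf n}_\omega$ lies within $C/L$ of
\[
Z_\omega^{\mathbf n}:=\{\zeta\in Z'_\omega:|\nu(\zeta)-\mathbf n|\le2r^{-d-1}\}.
\]
Call $\mathbf n$ significant at $u$ if $\|\phi_{u,r}G^{\mathbf n}\|_2\ge r^{-d^2}$. Call $u$ narrow if all its significant vectors lie within $1/r$ of one proper subspace $W''$ of $W'$.

Suppose that half of $K'$ is narrow. Apply \eqref{localize} to this half and to $g=|\psi F|^2+|G'|^2$. At the resulting point $u$, the insignificant terms contribute $O(1/r)$ to $\phi_{u,r}G'$ in $L^2$. By Bernstein's inequality, the same is true in $L^\infty$. So the scale $r$, the cutoff $\phi_{u,r}\psi$, the set $K'\cap B(u,r)$, the function $2\phi_{u,r}\sum_{\mathbf n\text{ significant}}G^{\mathbf n}$ and the subspace $W''$ form a state. This contradicts minimality.

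At a point that is not narrow, there are significant vectors $\mathbf n_1,\dots,\mathbf n_e$, each at distance at least $1/r$ from the span of the previous ones. One such tuple serves a set $K_1\subset K'$ with $|K_1|\ge r^{-C}|K'|$. Define
\[
H_j(u):=r^{d^2}\big(\phi(h/r)\,G_\omega^{\mathbf n_j}(u+h)\big)_{\omega,h}\in L^2(d\omega\,dh).
\]
Then $|H_j|\ge1$ on $K_1$ and $\|H_j\|_2^2\le L^{o(1)}|K_1|$. By Fubini's theorem, half of $K_1$ lies on translates $\Sigma$ of $W'$ for which
\begin{equation}\label{plane}
\mu:=|K_1\cap\Sigma|>0,\qquad\sum_j\|H_j\|_{L^2(\Sigma)}^2\le L^{o(1)}\mu .
\end{equation}

On such a translate, use $\mathbf n_1,\dots,\mathbf n_e$ as a basis. This distorts measure by a factor $r^{O(1)}$. The dual coordinates are $\eta_j=\zeta\cdot\mathbf n_j$. We check the hypothesis of Lemma \ref{lem:multi}.

Consider the values taken by $\eta_j$ on the part of $Z_\omega^{\mathbf n_j}$ where $\eta$ lies in a cube of side $C/\rho$. They form $O(1)$ intervals. Choose a definable curve $\zeta(s)$ in this part, defined on these intervals, with $\eta_j(s)=s$. Every coordinate of $\zeta(s)$ and of $\eta(s)$ is continuous and monotone on each of $O(1)$ pieces. Since $\nu\cdot\zeta'=0$, splitting $\mathbf n_j-\nu$ into its components in $W'$ and $W'^\perp$ gives
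\[
1=(\mathbf n_j-\nu)\cdot\zeta'\lesssim r^{-d-1}r^{e-1}|\eta'|+L^{-1}|\zeta'| .
\]
Integrating in $s$, we see that the intervals have total length $O(1/(r\rho)+1/L)$. The thickening by $C/L$ is harmless when $r\rho\le L$.

Thus Lemma \ref{lem:multi} applies. Since $r\to\infty$ and $r=L^{o(1)}$, it combines with \eqref{plane} to give $\mu^{e-1}\le L^{o(1)}(\mu/L)^e$. That is, $\mu\ge L^{e-o(1)}$. We take as the new $K'$ the part of $K_1$ lying on these translates.
\end{proof}

\subsection{Induction on the dimension}

\begin{proof}[Proof of Theorem \ref{thm:inv}]
Let $\R^N=V\oplus W$ be an orthogonal decomposition. Taking the Fourier transform along $W$, we view a function $F$ on $\R^N$ as a function $\mathbf F:V\to L^2(W,d\omega)$. Consider all collections $(R',A',F_i',V)$, defined along a subsequence, such that $R'\le R$, $A\le A'=(R')^{o(1)}$, condition (i) holds with $R'$, and (ii) and (iii) hold with $R'$ and $A'$ for the vector-valued functions on $V$. If $V=\{0\}$, we use counting measure. The given data form such a collection with $V=\R^N$. Take one with $d=\dim V$ minimal, and drop the primes. Put $K:=\{u\in V:|\mathbf F(u)|\ge1\}$.

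Choose $M$ with $A=M^{o(1)}$ and $M=R^{o(1)}$. For $\omega\in W$, let
\[
\Sigma_\omega:=\{\zeta\in V:\zeta+\omega\in\pi(\Gamma^{1/R})\}.
\]
Call $\omega$ fat if $\Sigma_\omega$ contains a ball of $V$ of radius $1/M$, and thin otherwise. When $d=0$, fat means that $\Sigma_\omega$ is not empty.

Let $\omega$ be fat, and let $(\theta,\zeta+\omega)\in\Gamma^{1/R}$, where $\zeta$ is the center of the ball. If another point $(\theta',\zeta'+\omega)\in\Gamma^{1/R}$ with $\zeta'\in V$ has $|\theta'-\theta|\ge1/M$, then the two points form a $(CM)^{-1}$-chord. If this happens infinitely often, the theorem is proved. Assume that it does not.

Partition $\R$ into intervals $I$ of length $1/M$. For each fat $\omega$, at most three of the components $\mathbf F_{I,\omega}$ are non-zero. By (ii), the fat part of $\mathbf F$ satisfies
\[
|\mathbf F^{\mathrm{fat}}|^2\le3\sum_I|\mathbf F_I|^2\lesssim A^2/M=o(1).
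\]
So $G:=2\mathbf F^{\mathrm{thin}}$ satisfies $|G|\ge1$ on $K$. In particular $d\ge1$. For thin $\omega$, the set $\Sigma_\omega$ lies within $1/M$ of its boundary $Z_\omega$, which has dimension less than $d$.

Apply Lemma \ref{lem:sat} to $\mathbf F$ and $G$. Let $V'$ be the orthogonal complement of $W'$ in $V$, and let $K''$ be the projection of $K'$ to $V'$. Then $|K'|\lesssim L^e|K''|$. For $u'\in V'$,
\[
\int_{u'+W'}|\psi\mathbf F_I|^2\lesssim L^eA^2|I|^2,
\qquad\text{and}\qquad
\int_{u'+W'}|\psi\mathbf F|^2\ge L^{e-o(1)}\ \text{ if }u'\in K'' .
\]
Also $\|\psi\mathbf F\|_2^2\le L^{e+o(1)}|K''|$. Multiplication by $\psi$ enlarges spectra by at most $C/L$. Hence the functions $L^{-e/2+o(1)}\psi F_i$ form a collection with scale $L/C$ and subspace $V'$. This contradicts the minimality of $d$.
\end{proof}

\section{$L^p$ bounds: Degenerate critical points}\label{sec:degcrit}

In Sections \ref{sec:degcrit}--\ref{sec:alg} we take $k=1$. We allow an auxiliary parameter $y$ in a compact definable set $Y$, and usually suppress it. Thus $\gamma(y;v,\theta)$ is analytic near $Y\times\overline J\times\overline U$, where $J$ and $U$ are bounded intervals. We assume that none of these curves lies in a hyperplane. By compactness there is $\ell\ge3$ with
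\begin{equation}\label{type}
\max_{1\le j\le\ell}|\xi\cdot\partial_\theta^j\gamma|\simeq|\xi| .
\end{equation}
Let $Q:=J\times U\times\{1/4<|\xi|<4\}$. All symbols $b(v,\theta,\xi)$ are supported in a fixed compact set $Q_0\subset Q$. Put
\[
T[b]f(x,v):=(2\pi)^{-n}\iint e^{i\xi\cdot(x+\gamma(v,\theta))}\,b(v,\theta,\xi/\lambda)\,\widehat f(\xi)\,d\theta\,d\xi .
\]

The next estimate shows that frequencies where $\xi\cdot\gamma_{\theta\theta}$ is small are harmless, even at a fixed time. Estimates of this kind underlie \cite{PS07,KLO23}. We give a proof, by the iteration of Pramanik and Seeger, because we need the factor $\beta$ and uniformity in the curve.

\begin{proposition}\label{prop:fixed}
Let $p\ge\ell(\ell-1)$ and $\lambda^{-1/\ell}\le\beta\le1$. Let $b=b_0\,\chi_0(\xi\cdot\gamma_{\theta\theta}/\beta)$, where $b_0$ and $\chi_0$ lie in bounded subsets of $C_c^\infty$. Then for every $\epsilon>0$, uniformly in $y$, $v$ and $\beta$,
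\[
\|T[b]f(\cdot,v)\|_p^p\lesssim_\epsilon\beta\,\lambda^{-1+\epsilon}\|f\|_p^p .
\]
\end{proposition}

We use the decoupling theorem of Bourgain, Demeter and Guth \cite{BDG16}, combined with H\"older's inequality. If $p\ge e(e+1)$, and $F_1,\dots,F_\kappa$ have spectra in $O(\kappa^{-e})$-neighborhoods of consecutive arcs of length $1/\kappa$ of the moment curve in $\R^e$, then
\begin{equation}\label{BDG}
\Big\|\sum_iF_i\Big\|_p^p\lesssim_\epsilon\kappa^{\,p-1-e(e+1)/2+\epsilon}\sum_i\|F_i\|_p^p .
\end{equation}
By Fubini's theorem, the same holds for functions on $\R^n$ whose spectra are mapped into these neighborhoods by one linear map $\R^n\to\R^e$.

\begin{proof}[Proof of Proposition \ref{prop:fixed}]
Let $\kappa\simeq\lambda^\epsilon$ be an integer, with $\epsilon$ small. The exponents $C$ below do not depend on $\epsilon$. For $|\xi|\simeq\lambda$ write
\[
g(\theta):=\xi\cdot\gamma(v,\theta),\qquad\mathbf g:=(g',\dots,g^{(\ell)}),\qquad\mc N(c):=\Big(\sum_{j=2}^\ell|c_j|^{2\ell!/j}\Big)^{1/(2\ell!)} .
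\]
We first insert the cutoff $\chi(g'/(\kappa\mc N(\mathbf g)))$. On the support of the complementary cutoff, \eqref{type} shows that $\mu:=|g'|/\kappa\gtrsim\max(\mc N(\mathbf g),\lambda^{1/\ell})$. There $g^{(j)}=O(\mu^j)$ for all $j\ge2$, and the $j$-th derivative of the amplitude is $O(\mu^j)$. Each integration by parts in $\theta$ gains a factor $1/\kappa$. So the complementary part has $L^2$ norm $O(\lambda^{-\infty})$ and $L^\infty$ norm $\lambda^{O(1)}$, and we may discard it.

Next, by a smooth partition of unity, we localize $\mathbf g(\theta)$ to a box with center $c$ and sides $\simeq\kappa^{-\ell}(1+|c_j|)$. There are $O((\kappa^\ell\log\lambda)^\ell)$ boxes, so it suffices to treat one. Let $T_I$ be the resulting operator with $\theta$ restricted to an interval $I$. Put
\[
\rho_*:=1/\mc N(c),\qquad N(\rho):=\max_{1\le j\le\ell}|c_j|\rho^j .
\]
We have $|c_1|\lesssim\kappa/\rho_*$ and $|c_2|\lesssim\beta\lambda$. Hence
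\begin{equation}\label{rho}
N(1)\simeq\lambda,\qquad1\lesssim N(\rho_*)\lesssim\kappa,\qquad\rho_*^{-2}\lesssim\beta\lambda+\lambda^{2/3}\lesssim\beta\lambda .
\end{equation}

We pass from intervals $I$ of length $\rho$ to subintervals $I'$ of length $\rho/\kappa$, for $\rho=1,\kappa^{-1},\dots$, as long as $\rho\ge\kappa\rho_*$. Call a step good if $\rho\le\kappa^{-\ell}$ and one term $|c_d|\rho^d$ of $N(\rho)$ exceeds all the others by a factor $\kappa^\ell$. All but $O_\ell(1)$ steps are good. At a good step, $N(\rho)/N(\rho/\kappa)=\kappa^d$.

Consider a good step. Let $\theta_0$ be the right endpoint of $I$, let $\theta\in I$, and let $u:=(\theta_0-\theta)/\rho$. If $\mathbf g(\theta)$ lies in the box, then Taylor's formula and the bound $\lambda\rho^{\ell+1}\lesssim\rho N(\rho)$ give
\[
\frac{\rho^jg^{(j)}(\theta_0)}{c_d\rho^d}=\frac{u^{d-j}}{(d-j)!}+O(\kappa^{-\ell}),\qquad1\le j\le d-1 .
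\]
The left hand sides are linear in $\xi$, so \eqref{BDG} applies with $e=d-1$. For $d=1$ it is just H\"older's inequality. Since $(d-2)(d-3)\ge0$, we have $p-1-d(d-1)/2\le p+2-2d$. Therefore
\[
\|T_If\|_p^p\lesssim_\epsilon\kappa^{p+2+\epsilon}\Big(\frac{N(\rho/\kappa)}{N(\rho)}\Big)^2\sum_{I'\subset I}\|T_{I'}f\|_p^p .
\]
At a bad step this holds with an extra factor $\kappa^C$, by H\"older's inequality. Multiplying over all steps and using \eqref{rho}, we obtain
\begin{equation}\label{tele}
\|T_Uf\|_p^p\lesssim_\epsilon\kappa^C\rho_*^{-p-2}\lambda^{-2}\sum_I\|T_If\|_p^p,\qquad\rho_*\le|I|<\kappa\rho_* .
\end{equation}

For each $\theta$, the symbol is the Fourier transform of a measure of mass $O(1)$, because each cutoff is a normalized bump function of linear forms in $\xi$. So $\|T_If\|_\infty\lesssim\kappa\rho_*\|f\|_\infty$. For each $\xi$, the set of $\theta$ for which $\mathbf g(\theta)$ lies in the box consists of $O(1)$ intervals. On these, $|g'|\lesssim\kappa/\rho_*$ and $|g^{(j)}|\simeq\rho_*^{-j}$ for some $j\ge2$, so they have length $O(\kappa\rho_*)$. By Plancherel's theorem, $\sum_I\|T_If\|_2^2\lesssim(\kappa\rho_*)^2\|f\|_2^2$. By interpolation, the sum in \eqref{tele} is $O((\kappa\rho_*)^p\|f\|_p^p)$. The last bound in \eqref{rho} completes the proof.
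\end{proof}

\section{$L^p$ bounds: Non-degenerate critical points}\label{sec:carrier}

\subsection{Ruled sets and carriers}

\begin{definition}\label{def:ruled}
A ruled set for a family of curves $\gamma(v,\theta)$ consists of an open interval $J'$, a connected analytic submanifold $\Xi\subset\R^n$, an analytic function $\Theta$ near $J'\times\Xi$, and vectors $w(v,\xi)\in\R^n$, with the following properties.
\begin{enumerate}
\item[(1)] $\xi\cdot\gamma_\theta(v,\Theta(v,\xi))=0$, and $h(v,\xi):=\xi\cdot\gamma_v(v,\Theta(v,\xi))\ne0$.
\item[(2)] For $v\in J'$ and $\xi\in\Xi$, a short segment $\{\xi+sw(v,\xi):|s|<s_0\}$ lies in $\Xi$, and $h(v,\cdot)$ is affine on it.
\item[(3)] $w(v',\xi)\cdot\gamma_\theta(v,\Theta(v,\xi))\ne0$ for all $v,v'\in J'$ and $\xi\in\Xi$.
\end{enumerate}
\end{definition}

By (3), no function $\Theta(v,\cdot)$ is constant on any of the segments. The essential point is that $\Xi$ does not depend on $v$.

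Consider a sequence $\lambda\to\infty$, together with parameters $y\in Y$, symbols $b$, and functions $f\in L^2$ with $|f|\le1$. We call $b$ \underline{admissible} if each of its derivatives is bounded by $\lambda^{o(1)}$, and
\[
|\xi\cdot\gamma_{\theta\theta}|\ge\lambda^{-o(1)},\qquad|\xi\cdot\gamma_v|\ge\lambda^{-o(1)}\qquad\text{on }\supp b .
\]
Then $\|T[b]f\|_\infty\le\lambda^{o(1)}$. We call $b$ \underline{negligible} if there is $\eta>0$ such that, for all large $\lambda$ in the sequence,
\[
\|T[b]f\|_{L^4(\R^{n+1})}^4\le\lambda^{-1-\eta}\|f\|_2^2 .
\]

\begin{proposition}\label{prop:neg}
Suppose that $\gamma(y;\cdot,\cdot)$ has no ruled set for any $y\in Y$. Then, along every sequence, every admissible symbol is negligible.
\end{proposition}

Let
\[
\mc C:=\{(y,v,\theta,\xi)\in Y\times Q:\ \xi\cdot\gamma_\theta=0,\ \xi\cdot\gamma_{\theta\theta}\ne0,\ \xi\cdot\gamma_v\ne0\}.
\]
Locally, $\mc C$ is a graph $\theta=\Theta(y;v,\xi)$. We define $h$ as above, and write $\iota(v,\xi):=(y,v,\Theta,\xi)$. A definable set $V\subset\mc C$ is a \underline{carrier} if, along every sequence, an admissible $b$ is negligible whenever $\{y\}\times\supp b$ has distance at least $\lambda^{-o(1)}$ from $V$. Our aim is to show that the empty set is a carrier.

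For a definable set $V\subset\mc C$, we introduce two definable subsets of $\overline V\cap\mc C$.
\begin{itemize}
\item $V^\flat$ consists of the points $\iota(v,\xi)$ such that $\iota(v',\xi)\in\overline V$ for all $v'$ near $v$.
\item $V^\sharp$ consists of the points $\iota(v,\xi)$ for which there is $w$, with $w\cdot\gamma_\theta(v,\Theta(v,\xi))\ne0$, such that for small $|s|$ we have $\iota(v,\xi+sw)\in\overline V$ and $h(v,\xi+sw)$ is affine in $s$.
\end{itemize}

\begin{lemma}\label{lem:carrier}
The set $\mc C$ is a carrier. If $V$ is a carrier, then so are $V^\flat$ and $V^\sharp$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:neg}, assuming Lemma \ref{lem:carrier}]
Suppose that the empty set is not a carrier. Take a carrier $V$ of minimal dimension. Then $V^\flat$ and $(V^\flat)^\sharp$ have the same dimension as $V$. Since frontiers have smaller dimension, there is a non-empty relatively open subset $\mc V$ of $\overline V$ that is an analytic manifold and lies in both $V^\flat$ and $(V^\flat)^\sharp$.

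After shrinking $\mc V$, the map $y$ has constant rank on $\mc V$, and the vector $w$ can be chosen continuously on $\mc V$. Take a level set of $y$, and use the coordinates $(v,\xi)$. Since $\mc V\subset V^\flat$, the vector field $\partial_v$ is tangent to the level set. So the level set is locally a product $J'\times\Xi$. Conditions (1) and (2) of Definition \ref{def:ruled} hold. After a further shrinking, (3) holds by continuity. This is a ruled set, a contradiction.
\end{proof}

\subsection{Proof of Lemma \ref{lem:carrier}: A reduction}

Let $V^*$ be one of $\mc C$, $V^\flat$, $V^\sharp$. Suppose that an admissible symbol $b$, supported at distance at least $\lambda^{-o(1)}$ from $V^*$, is not negligible. Along a subsequence, $\|T[b]f\|_4^4\ge\lambda^{-1-o(1)}\|f\|_2^2>0$. Choose $\beta=\lambda^{-o(1)}$, tending to zero, such that on $\supp b$ the three quantities
\begin{equation}\label{three}
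|\xi\cdot\gamma_{\theta\theta}|,\qquad|\xi\cdot\gamma_v|,\qquad\operatorname{dist}(\,\cdot\,,V^*)
\end{equation}
are at least $2\beta$. Splitting $b$ into $\lambda^{o(1)}$ pieces, we may assume that its support has diameter at most $\beta^5$. By non-stationary phase, $|\xi\cdot\gamma_\theta|\le\beta^5$ somewhere on the support. Hence the support lies within $O(\beta^4)$ of a point $(y,v_0,\theta_0,\xi_0)\in\mc C$. If $V^*=\mc C$, this is already a contradiction.

Fix a small constant $\beta_0$. A window of size $\beta\le\beta_0$ is a ball
\[
\mc W=\{(v,\xi):|(v,\xi)-(v_0,\xi_0)|\le\beta^3\}
\]
attached to a point $(y,v_0,\theta_0,\xi_0)\in\mc C\cap(Y\times Q_0^\beta)$ at which the quantities \eqref{three} are at least $\beta$. The branch $\Theta$ through this point is analytic on $\mc W$, and $\Theta=\theta_0+O(\beta^2)$ there. Consequently
\begin{equation}\label{miss}
\iota(\mc W)\subset\mc C\setminus V^* .
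\end{equation}
Put
\[
\mc W_\varepsilon:=\{(v,\xi)\in\mc W:\iota(v,\xi)\in V^\varepsilon\},\qquad
\Gamma_{v,\varepsilon}:=\{(\Theta(v,\xi),\xi,h(v,\xi)):(v,\xi)\in\mc W_\varepsilon\}.
\]

\begin{claim}\label{claim:loj}
There is $C$ such that the following holds for all small $\delta$, all $\varepsilon\le\delta^C$, and all windows of size at least $\delta$.
\begin{enumerate}
\item[(1)] If $V^*=V^\flat$, then $\mc W_\varepsilon$ contains no segment of length $\delta$ parallel to the $v$-axis.
\item[(2)] If $V^*=V^\sharp$, then no set $(\Gamma_{v,\varepsilon})^\varepsilon$ has a $\delta$-chord.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:loj}]
First let $\varepsilon=0$. The midpoint of a segment as in (1) would give a point of $V^\flat$. A chord as in (2) would give a segment in $\mc W_0$ on which $h(v,\cdot)$ is affine. The function $\Theta(v,\cdot)$ is analytic on the convex set $\mc W$ and takes two different values on the line containing this segment. So its derivative along the segment is non-zero at some interior point, and this gives a point of $V^\sharp$. Both conclusions contradict \eqref{miss}.

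For fixed $\delta$, the windows of size at least $\delta$ form a compact family. So both statements hold for all small $\varepsilon>0$. The supremum of the admissible $\varepsilon\le1$ is a positive definable function of $\delta$, and hence exceeds a power of $\delta$.
\end{proof}

Our symbol $b$ is supported over a window of size $\beta$. Choose $A=\lambda^{o(1)}$ that dominates $1/\beta$ and the derivatives of $b$ up to order $n+2$, and such that
\begin{equation}\label{extremal}
\|T[b]f\|_\infty\le A,\qquad\|T[b]f\|_2^2\le A\lambda^{-1}\|f\|_2^2,\qquad\|T[b]f\|_4^4\ge A^{-1}\lambda^{-1}\|f\|_2^2 .
\end{equation}
The middle bound comes from stationary phase. Next choose $R=\lambda^{o(1)}$ with $A=R^{o(1)}$. By a smooth cutoff at scale $R^{-2}$, write $b=b^{\mathrm{near}}+b^{\mathrm{far}}$. Here $b^{\mathrm{near}}$ is supported within $2R^{-2}$ of $V$, and $b^{\mathrm{far}}$ at distance at least $R^{-2}$ from $V$. Since $V$ is a carrier, $b^{\mathrm{far}}$ is negligible. On $\supp b^{\mathrm{near}}$ we have $\xi\cdot\gamma_\theta=O(R^{-2})$, and therefore
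\begin{equation}\label{near}
|\theta-\Theta(v,\xi)|\lesssim AR^{-2},\qquad(v,\xi)\in\mc W_{1/R}.
\end{equation}

\subsection{The case $V^*=V^\flat$}

By stationary phase, the multiplier of $T[b^{\mathrm{near}}]$ is $O(A^C\lambda^{-1/2})$. The derivatives of the cutoff enter only the error term, which is at most $\lambda^{-1+o(1)}$. For fixed $\xi$, the multiplier vanishes unless $(v,\xi)\in\mc W_{1/R}$. These $v$ form $O(1)$ intervals. By Claim \ref{claim:loj}, each has length at most $R^{-c}$ for a fixed $c>0$. Thus
\[
\|T[b^{\mathrm{near}}]f\|_2^2\lesssim A^CR^{-c}\lambda^{-1}\|f\|_2^2 .
\]
We have the pointwise bound $|T[b]f|^4\lesssim A^2|T[b^{\mathrm{near}}]f|^2+|T[b^{\mathrm{far}}]f|^4$. Integrating it contradicts \eqref{extremal}.

\subsection{The case $V^*=V^\sharp$}

For $z\in\R^{n+1}$, put $F(z):=2A\,T[b]f(z/\lambda)$, and let $K:=\{|F|\ge1\}$. By \eqref{extremal}, the set $K$ carries at least three quarters of $\int|F|^4$. Hence
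\[
\|F\|_2^2+\lambda^n\|f\|_2^2\le A^C|K| .
\]
Split $b=\sum_ib_i$ smoothly in $\theta$, with $b_i$ supported within $R^{-2}$ of $\theta_i:=iR^{-2}$. Correspondingly, $F=\sum_iF_i$ and $F_i=F_i^{\mathrm{near}}+F_i^{\mathrm{far}}$. Integrating in $\theta$ last gives
\begin{equation}\label{pieces}
\|F_i\|_\infty\le A^CR^{-2}.
\end{equation}
Apply the carrier property of $V$ to $b_i^{\mathrm{far}}$, choosing the worst $i$ for each $\lambda$. This gives $\sum_i\|F_i^{\mathrm{far}}\|_4^4\le\lambda^{-\eta}|K|$ for some $\eta>0$. By \eqref{localize}, there is $z_1\in K$ such that $\psi:=\phi_{z_1,R^2}$ satisfies
\begin{equation}\label{ball}
\int\psi^2\Big(|F|^2+\lambda^\eta\sum_i|F_i^{\mathrm{far}}|^4\Big)\le A^C|K\cap B(z_1,R^2)| .
\end{equation}
In particular, $\|\psi F_i^{\mathrm{far}}\|_2$ is bounded by a negative power of $\lambda$. The gradient of $\psi F_i^{\mathrm{far}}$ is at most $\lambda^{o(1)}$, so its $L^\infty$ norm is also bounded by a negative power of $\lambda$.

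Let $v_1$ be the last coordinate of $z_1/\lambda$. In the definition of $F_i^{\mathrm{near}}$, freeze the symbol at $v=v_1$, and replace $\gamma(v,\theta)$ by $\gamma(v_1,\theta)+(v-v_1)\gamma_v(v_1,\theta)$. Call the result $\widetilde F_i$. Then
\[
|\widetilde F_i(z)-F_i^{\mathrm{near}}(z)|\le\lambda^{-1+o(1)}(1+|z-z_1|)^2 .
\]
So $G_i:=2\psi\widetilde F_i$ differs from $2\psi F_i$ by at most a negative power of $\lambda$, both in $L^2$ and in $L^\infty$.

The spectrum of $G_i$ lies within $R^{-2}$ of the points $(\xi,\xi\cdot\gamma_v(v_1,\theta))$ with $(v_1,\theta,\xi)\in\supp b_i^{\mathrm{near}}$. By \eqref{near}, the functions $G_i$ satisfy condition (i) of Theorem \ref{thm:inv} with $\Gamma=\Gamma_{v_1,1/R}$. These sets belong to one definable family. By \eqref{pieces} and \eqref{ball}, conditions (ii) and (iii) hold with $A^C$ in place of $A$.

Theorem \ref{thm:inv} gives $L\le R$ with $A=L^{o(1)}$, and a $\delta$-chord of $(\Gamma_{v_1,1/L})^{1/L}$ with $\delta=L^{-o(1)}$. Since $\beta\ge1/A$, we may assume that $\delta\le\beta$. This contradicts Claim \ref{claim:loj}, and finishes the proof of Lemma \ref{lem:carrier}.\qed

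\section{$L^p$ bounds: The structure of ruled sets}\label{sec:alg}

\begin{proposition}\label{prop:alg}
Let $\gamma(v,\theta)$ be an analytic family of curves, none of which lies in a hyperplane. If $\gamma$ has a ruled set, then it satisfies (b).
\end{proposition}

Throughout this section we fix a ruled set with $\dim\Xi$ minimal. Let $X\subset\C^n$ be the Zariski closure of the cone over $\Xi$. It is irreducible, it is defined over $\R$, and it does not depend on $v$. A plane means a two-dimensional complex linear subspace.

\subsection{The geometry at a fixed time}

Fix $v\in J'$. Let $\mc A\subset\C^{2n}$ be the Zariski closure of the arc $\theta\mapsto(\gamma_\theta,\gamma_v)(v,\theta)$. It is irreducible. Choose finitely many points of $\mc A$ such that every polynomial of degree at most two that vanishes at them vanishes on $\mc A$. By Bertini's theorem, these points lie on an irreducible algebraic curve in $\mc A$. Let $C$ be the compact Riemann surface of this curve, and let $(\mathbf a,\mathbf b)$ be the resulting meromorphic map from $C$ to $\mc A$. For $\zeta=(\xi,\tau)\in\C^{n+1}$, define meromorphic functions on $C$ by
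\[
\sA\zeta=\sA\xi:=\xi\cdot\mathbf a,\qquad\sB\zeta:=\xi\cdot\mathbf b-\tau .
\]
The map $\xi\mapsto\sA\xi$ is injective, because $S_v$ lies in no hyperplane. Let $C^\circ$ be the complement of the finite set where $\mathbf a$ or $\mathbf b$ has a pole or $\mathbf a$ annihilates $X$.

A plane $\Lambda\subset\C^n$ defines a non-constant holomorphic map $t_\Lambda:C\to\PP\Lambda$. It sends a generic point $c$ to the line $\{\xi\in\Lambda:\sA\xi(c)=0\}$. A base point of $\Lambda$ is a point of $C^\circ$ where $\sA\xi$ vanishes for every $\xi\in\Lambda$. There are finitely many base points.

Call a plane $P\subset\C^{n+1}$ \underline{special} if
\begin{equation}\label{special}
\sA\zeta\cdot\sB\zeta'=\sA\zeta'\cdot\sB\zeta\qquad\text{for all }\zeta,\zeta'\in P .
\end{equation}
Lift a segment from Definition \ref{def:ruled}(2) to the graph of $h(v,\cdot)$. The plane that it spans is special. Indeed, the corresponding identity on the original arc holds at every value of $\Theta$ on the segment, and hence on $\mc A$.

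Let $\widetilde X\subset\C^{n+1}$ be the Zariski closure of the cone over $\{(\xi,h(v,\xi)):\xi\in\Xi\}$. It is irreducible. The union of the special planes contained in $\widetilde X$ is Zariski closed, so it is all of $\widetilde X$. Since $\sA$ is injective, no special plane contains $(0,1)$. Therefore
\begin{equation}\label{bounded}
|\tau|\lesssim|\xi|\quad\text{on }\widetilde X ,
\end{equation}
and the projection $\widetilde X\to X$ is finite and surjective. Let $r=r(v)$ be its degree. We shall use repeatedly that a rational function on a complex vector space which is $O(|\xi|)$ is linear.

Choose a closed irreducible family of special planes in $\widetilde X$ that covers $\widetilde X$. After cutting it by general hyperplanes in the Grassmannian, we may assume that only finitely many of its members pass through a generic point of $\widetilde X$. Outside a proper closed subcone of $X$, every point then has a neighborhood $\Omega\subset X$ on which the following objects are defined and depend holomorphically on $\xi$, for $1\le j\le r$.
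\begin{itemize}
\item The distinct lifts $\zeta_j(\xi)=(\xi,\tau_j(\xi))\in\widetilde X$.
\item A plane of the family through $\zeta_j(\xi)$, and its projection $\Lambda_j(\xi)\subset X$. This plane does not change when $\xi$ moves slightly inside $\Lambda_j(\xi)$.
\item The points of the set $D_j(\xi):=\{c\in C^\circ:\sA\zeta_j(c)=\sB\zeta_j(c)=0\}$.
\end{itemize}
The sets $D_j$ are disjoint. By irreducibility, the numbers $d':=\#D_j$ and $d:=\deg t_{\Lambda_j}$ do not depend on $j$. We may also assume that the fibre of $t_{\Lambda_j}$ over $\xi$ consists of $d$ distinct points of $C^\circ$ that are not base points. By \eqref{special}, these points lie in $D_j(\xi)$. So $d\le d'$.

In the rest of this subsection we assume that $r\ge2$.

\begin{claim}\label{claim:fixed}
Let $\xi\in\Omega$, let $P\subset\widetilde X$ be any special plane through $\zeta_i(\xi)$, and let $\Lambda$ be its projection. If $j\ne i$, then $D_j$ is constant along $\Lambda$ near $\xi$, and is contained in a single fibre of $t_\Lambda$.
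\end{claim}

\begin{proof}[Proof of Claim \ref{claim:fixed}]
Let $\xi'\in\Lambda$ be near $\xi$, so that $\zeta_i(\xi')\in P$. At a point $c\in D_j(\xi')$ we have
\[
\sA\xi'(c)=0,\qquad\sB\zeta_i(\xi')(c)=\tau_j(\xi')-\tau_i(\xi')\ne0 .
\]
By \eqref{special}, $c$ is a base point of $\Lambda$. So $D_j$ is constant. Again by \eqref{special}, the linear forms defined on $P$ by $\sA$ and $\sB$ have the same kernel at points near $c$. Hence $t_\Lambda(c)$ is the kernel of the form $\xi'\mapsto\sB\zeta_i(\xi')(c)$. This form equals $\tau_j-\tau_i$, which does not depend on $c\in D_j$.
\end{proof}

Applying the claim to $\Lambda_i$ gives $d'=d$. So every $D_j$ is a full fibre of every $t_{\Lambda_i}$, with no multiplicities. Two maps $C\to\PP^1$ that have two fibres in common differ by a M\"obius transformation. Hence there is a meromorphic function $t$ on $C$, depending on $\xi$, and there are distinct $z_1,\dots,z_r\in\C$, such that
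\[
D_j(\xi)=t^{-1}(z_j),\qquad\sA(\Lambda_j)=\sA\xi\cdot\operatorname{span}\{1,(t-z_j)^{-1}\}.
\]
The linear space $X^+(\xi):=\Lambda_1(\xi)+\dots+\Lambda_r(\xi)$ therefore has dimension $r+1$, and
\begin{equation}\label{Xplus}
\sA(X^+(\xi))=\Big\{\sA\xi\cdot\frac{q(t)}{\prod_j(t-z_j)}:\ q\text{ a polynomial of degree at most }r\Big\}.
\end{equation}
Moving $\xi$ inside $\Lambda_i$ multiplies $\sA\xi$ by a constant multiple of $(t-z_i')/(t-z_i)$. It replaces $z_i$ by $z_i'$, and it preserves $t$, the other $z_j$, and $X^+$. Such moves, for $i=1,\dots,r$, fill a neighborhood of $\xi$ in $X^+(\xi)$. We conclude that
\begin{equation}\label{local}
X^+(\xi)\subset X,\qquad X^+\text{ is constant on a neighborhood of $\xi$ in }X^+(\xi).
\end{equation}
On this neighborhood, $z_1,\dots,z_r$ vary freely.

The next lemma links different times.

\begin{lemma}\label{lem:rigid}
Let $\xi\in\Xi\cap\Omega$ and $v'\in J'$. The plane $\Lambda$ spanned by $\xi$ and $w(v',\xi)$ is contained in $X^+(\xi)$.
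\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:rigid}]
We have $\Lambda\subset X$. For generic $c\in C$, let $\xi_c$ span the line $t_\Lambda(c)$. Then
\begin{equation}\label{lift}
(\xi_c,\ \xi_c\cdot\mathbf b(c))\in\widetilde X .
\end{equation}
Indeed, this is an algebraic condition on $(\mathbf a,\mathbf b)$. On the original arc it holds at every value of $\Theta(v,\cdot)$ on the segment $\xi+sw(v',\xi)$. These values fill an interval, by Definition \ref{def:ruled}(3). So the condition holds on $\mc A$.

By continuity, it suffices to show that $\Lambda\subset X^+(\xi')$ for generic $\xi'\in\Lambda$ near $\xi$. As $\xi'$ varies in $\Lambda$, each point of each $D_j(\xi')$ either moves or is a base point of $\Lambda$. By \eqref{lift}, the fibre of $t_\Lambda$ over a generic $\xi'$ consists exactly of the moving points, and has no multiplicities.

We will show that $t_\Lambda$ is a rational function of the function $t$ attached to $\xi'$. Then, for $w\in\Lambda$, the quotient $\sA w/\sA\xi'$ is a rational function of $t$ whose poles are simple and lie among the $z_j$. By \eqref{Xplus}, this gives $w\in X^+(\xi')$. Let $\mc I$ be the set of $j$ for which $D_j$ has a moving point. There are two cases.

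The first case is that $\tau_j$ is linear on $\Lambda$ for some $j\in\mc I$. Then $\zeta_j(\Lambda)$ is a plane in $\widetilde X$. It is special, since \eqref{special} holds at the moving points of $D_j$. By Claim \ref{claim:fixed}, each $D_i$ with $i\ne j$ is constant and lies in one fibre of $t_\Lambda$. So $\deg t_\Lambda\ge d$, while the fibre over $\xi'$ is contained in $D_j$. Hence $D_i$ and $D_j$ are both full fibres of $t_\Lambda$, and $t_\Lambda$ is a M\"obius transform of $t$.

The second case is that no $\tau_j$ with $j\in\mc I$ is linear on $\Lambda$. If a point $c\in D_j$ did not move, we would have $\tau_j(\xi')=\xi'\cdot\mathbf b(c)$. So all points of $D_j$ move when $j\in\mc I$. Let $C'$ be the normalization of the curve in $\PP\widetilde X$ traced by \eqref{lift}. Then $t_\Lambda$ factors as
\[
C\xrightarrow{\ \varphi\ }C'\longrightarrow\PP\Lambda .
\]
The fibre of the second map over $\xi'$ consists of the points $p_j=[\zeta_j(\xi')]$ with $j\in\mc I$, and $\varphi^{-1}(p_j)=D_j$. If $\mc I$ had only one element $j$, then $\tau_j$ would be rational on $\Lambda$, and hence linear by \eqref{bounded}. So $\#\mc I\ge2$.

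The divisors $D_j$ are linearly equivalent, being fibres of $t$. Pushing forward by $\varphi$ gives $d\,p_i\sim d\,p_j$ for $i,j\in\mc I$. Therefore $d\,(\#\mc I)\,p_j$ is equivalent to $d$ times a fibre of $C'\to\PP\Lambda$. Its class stays constant while $p_j$ moves. By Abel's theorem, $C'$ has genus zero. Now $\varphi$ and $t$ are maps to $\PP^1$ with two fibres in common. So $\varphi$ is a M\"obius transform of $t$, and $t_\Lambda$ is a rational function of $t$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:alg}}

In both cases below, the range of the transpose of $\Pi$ contains some $\xi\in\Xi$ and a vector $w=w(v',\xi)$. At $\theta=\Theta(v,\xi)$ we have $\xi\cdot\gamma_\theta=0$, $\xi\cdot\gamma_v\ne0$ and $w\cdot\gamma_\theta\ne0$. So $\Pi\gamma$ has rank two there. As in the proof of Lemma \ref{lem:linear}, it then suffices to solve \eqref{det} for every $v$ in some interval.

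The first case is that $r(v)=1$ on a countable dense subset of $J'$. For each such $v$, the function $h(v,\cdot)$ agrees on $\Xi$ with a rational function on $X$. Choose $\xi\in\Xi$ at which all these functions are regular, and fix $w=w(v',\xi)$ for one $v'$. By \eqref{bounded}, their restrictions to the plane spanned by $\xi$ and $w$ are linear. By continuity,
\[
h(v,\xi+sw)=u_1(v)+s\,u_2(v)\qquad\text{for all }v\in J' .
\]
Let $\Pi x:=(\xi\cdot x,w\cdot x)$ and $u:=(u_1,u_2)$. At $\theta=\Theta(v,\xi+sw)$, the covector $(1,s)$ annihilates both $\Pi\gamma_\theta$ and $\Pi\gamma_v-u$. These $\theta$ fill an interval. So \eqref{det} holds with $m=2$.

The second case is that $r(v)\ge2$ on a subinterval. Fix $v$ in it, and choose $\Omega$ meeting $\Xi$. Near a point of $\Xi\cap\Omega$ where the analytic map $\xi\mapsto X^+(\xi)$ has maximal rank on $\Xi$, its level sets are submanifolds of $\Xi$. By Lemma \ref{lem:rigid} and \eqref{local}, a level set contains a short segment in the direction $w(v',\xi)$ through each of its points, for every $v'\in J'$. So it is itself a ruled set. By minimality it is open in $\Xi$, and therefore $X\subset X^+(\xi)$. Together with \eqref{local}, this shows that $X=X^+(\xi)$ is a linear space of dimension $m=r+1$. Let $\Pi:\R^n\to\R^m$ be the surjection whose transpose has range $X\cap\R^n$.

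The trace $\sum_j\tau_j$ is a rational function on $X$. By \eqref{bounded}, it equals $\xi\cdot u_0$ for some $u_0\in\C^n$. Since the $z_j$ vary freely, there is a non-empty open set of $(c_1,\dots,c_r)\in C^r$ for each of which some non-zero $\xi\in X$ satisfies $c_j\in D_j(\xi)$ for all $j$. This $\xi$ annihilates every $\mathbf a(c_j)$, and also $\sum_j\mathbf b(c_j)-u_0$. Hence
\[
\det\Big(\Pi\mathbf a(c_1),\ \dots,\ \Pi\mathbf a(c_r),\ \sum_j\Pi\mathbf b(c_j)-\Pi u_0\Big)=0\qquad\text{on }C^r .
\]
The determinant has degree at most two in each pair $(\mathbf a(c_j),\mathbf b(c_j))$. By the choice of $C$, applied to one pair at a time, it vanishes on $\mc A^r$. This is \eqref{det} with $u=\operatorname{Re}\Pi u_0$, and the proof of Proposition \ref{prop:alg} is finished.\qed

\section{$L^p$ bounds: Finishing the proof}

We first prove \eqref{decay}, uniformly in a parameter.

\begin{proposition}\label{prop:uniform}
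Let $k\ge1$, let $Y$ be compact and definable, and let $J$ and $U$ be bounded. Let $\gamma(y;v,\theta)$ be analytic near $Y\times\overline J\times\overline U$. Suppose that no set $\gamma(y;v,U)$ with $y\in Y$ and $v\in\overline J$ lies in a hyperplane, and that no family $\gamma(y;\cdot,\cdot)$ is degenerate. If $a$ ranges over a bounded subset of $C_c^\infty(J\times U)$, then for every sufficiently large $p<\infty$, estimate \eqref{decay} holds with some $\eta>0$, uniformly in $y$ and $a$.
\end{proposition}

\subsection{Curves}

Let $k=1$ and $p=\ell(\ell-1)$. Let $\mc B(\lambda)$ be the best constant, over all $y$, $a$ and $|f|\le1$, in the inequality
\[
\Big\|\sup_v|T_\gamma P_\lambda f|\Big\|_p^p\le\mc B(\lambda)\|f\|_2^2 .
\]
It suffices to prove that $\mc B(\lambda)\lesssim\lambda^{-\eta}$. Indeed, this is an $L^p$ bound on indicator functions, and real interpolation with $L^\infty$ gives \eqref{decay} for all larger exponents. Suppose instead that $\mc B(\lambda)\ge\lambda^{-o(1)}$ along a sequence, and choose nearly extremal $y$, $a$ and $f$.

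Write $T_\gamma P_\lambda=T[b_0]$. For a number $\beta=\lambda^{-o(1)}\le1$ to be chosen, split $b_0=b_1+b_2+b_3$, where
\[
b_1:=b_0\,\chi(\xi\cdot\gamma_{\theta\theta}/\beta),\qquad b_2:=(b_0-b_1)\,\chi(\xi\cdot\gamma_v/\beta^2).
\]
We use the elementary facts
\begin{equation}\label{sobolev}
\Big\|\sup_v|F|\Big\|_p^p\le p\,\|F\|_{L^p_{x,v}}^{p-1}\|\partial_vF\|_{L^p_{x,v}},\qquad\partial_vT[b]=T[\,i\lambda(\xi\cdot\gamma_v)\,b+\partial_vb\,].
\end{equation}
Note also that $\|f\|_p^p\le\|f\|_2^2$.

Proposition \ref{prop:fixed} applies to $T[b_1]$ and to $\lambda^{-1}\partial_vT[b_1]$. So $b_1$ contributes at most $\mc E\beta$ to $\mc B(\lambda)$, where $1\le\mc E=\lambda^{o(1)}$ does not depend on $\beta$.

The operators $T[b_2]$ and $(\lambda\beta^2)^{-1}\partial_vT[b_2]$ have $L^\infty$ norm $O(1)$, since the cutoffs are Fourier transforms of measures of mass $O(1)$. They have $L^2$ norm $O((\lambda\beta)^{-1/2})$ by van der Corput's lemma. Here we use that $\xi\cdot\gamma_{\theta\theta}$ and $\xi\cdot\gamma_v$ change monotonicity $O(1)$ times in $\theta$. By interpolation and \eqref{sobolev}, $b_2$ contributes $O(\lambda\beta^2(\lambda\beta)^{-1})=O(\beta)$.

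The operators $T[b_3]$ and $\lambda^{-1}\partial_vT[b_3]$ have admissible symbols. By Proposition \ref{prop:alg} there are no ruled sets. So these symbols are negligible, by Proposition \ref{prop:neg}. Since $p\ge4$, the contribution of $b_3$ is at most a negative power of $\lambda$.

Choosing $\beta=\lambda^{-o(1)}$ with $\mc E\beta=o(\mc B(\lambda))$, we reach a contradiction. This proves Proposition \ref{prop:uniform} for $k=1$.

\subsection{Submanifolds of higher dimension}

Let $k\ge2$. We will average over the families of curves
\[
\gamma^u(y;v,s):=\gamma(y;v,\ u+\kappa_0(s)+v\kappa_1(s)),\qquad|s|\le1 .
\]
Here $\kappa_0$ and $\kappa_1$ are small $\R^k$-valued polynomials. The point $u$ ranges over a closed ball in $U$ whose interior contains the $\theta$-support of $a$. If $\varrho\in C_c^\infty((-1,1))$ has integral one, then
\[
T_\gamma f(x,v)=\iint f(x+\gamma^u(y;v,s))\,a(v,u+\kappa_0(s)+v\kappa_1(s))\,\varrho(s)\,ds\,du .
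\]
So it suffices to choose $\kappa_0$ and $\kappa_1$ such that the case $k=1$ applies, with parameter $(y,u)$.

Put $z(s):=(\kappa_0,\kappa_1,\kappa_0',\kappa_1')(s)\in\R^{4k}$. Let $G(\alpha,z)$ be analytic, where $\alpha$ lies in an open subset of $\R^D$ and $z$ in a small ball about the origin. Consider the set of $(\alpha,z^0,\dots,z^D)$ such that $G(\alpha,\cdot)\not\equiv0$ and $G(\alpha,z^i)=0$ for all $i$. It is a countable union of definable sets of dimension at most $D+(D+1)(4k-1)<4k(D+1)$. So its projection to the variables $(z^0,\dots,z^D)$ has measure zero. By Hermite interpolation, there are arbitrarily small polynomials $\kappa_0,\kappa_1$ such that, for every $\alpha$,
\begin{equation}\label{generic}
G(\alpha,z(s))=0\text{ for all }s\quad\Longrightarrow\quad G(\alpha,\cdot)\equiv0 .
\end{equation}
This can be arranged for finitely many functions $G$ at once.

Write $z=(z_0,z_1,z_2,z_3)$. First apply \eqref{generic} to $G=\xi\cdot\gamma(y;v,u+z_0+vz_1)-b$, with all other variables as parameters. It follows that none of our curves lies in a hyperplane.

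Next, for $2\le m\le n$, the determinant \eqref{det} for $\gamma^u$ is an analytic function of $z(s_1),\dots,z(s_{m-1})$ and of the parameters $y,u,v,\Pi,c'(v)$. Suppose that $\gamma^u$ satisfies (b). Apply \eqref{generic} to one $z(s_j)$ at a time, treating the others as parameters. With $\sigma=\Pi\gamma$, we obtain
\[
\det\Big(D_\theta\sigma(\theta_1)\alpha_1,\dots,D_\theta\sigma(\theta_{m-1})\alpha_{m-1},\ \sum_j\big(\sigma_v(\theta_j)+D_\theta\sigma(\theta_j)\alpha_j'\big)-c'(v)\Big)=0
\]
for all $v\in J'$, $\theta_j\in U$ and $\alpha_j,\alpha_j'\in\R^k$. For generic $\theta_j$ and $\alpha_j$, the first $m-1$ columns are independent. The identity then shows that all partial derivatives of the map \eqref{Phi} lie in their span. Also, $\Pi\gamma$ has rank at least two somewhere, because $\Pi\gamma^u$ does. So $\gamma$ satisfies (b), a contradiction. This finishes the proof of Proposition \ref{prop:uniform}.

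\begin{proof}[Proof of Theorem \ref{thm:main}, part (2)]
Estimate \eqref{decay} follows from Proposition \ref{prop:uniform} and a partition of unity. The low frequencies are controlled by the Hardy--Littlewood maximal function. Summing over dyadic $\lambda$, we see that $\sup_v|T_\gamma f|$ is bounded on $L^p$.

Let $E$ be a null set. Apply this bound to smooth functions increasing to the indicator function of an open set of small measure containing $E$. It follows that only a null set of $x$ is served by parameters $v\in J_0$. Each of the countably many remaining $v$ also serves only a null set, by Fubini's theorem.
\end{proof}

\subsection{Exceptional parameters}

\begin{proof}[Proof of Theorem \ref{thm:max}]
Statements (2) and (3) are equivalent by Theorem \ref{thm:main}. With the notation of \eqref{normal}, put
\[
\gamma_y(v,\theta):=\delta_v\widetilde\gamma(yv,\theta),\qquad\tfrac14\le v\le2 .
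\]
This is analytic in $y$ near $0$, and $\gamma_0$ is the principal part. For $y\ne0$ we have $\gamma(yv,\theta)=\delta_y\gamma_y(v,\theta)$.

Assume (1). By a linear change of variables, the maximal operators of the families $\gamma_y$ are uniformly bounded for small $y\ne0$. By Fatou's lemma, so is that of $\gamma_0$ on continuous functions. Hence suitable restrictions of $\gamma$ and $\gamma_0$ have no Nikodym sets. By part (1) of Theorem \ref{thm:main}, statement (3) follows.

Assume (3). Since $\gamma_0$ does not satisfy (a), the image of $\widetilde\gamma(0,\cdot)$ lies in no hyperplane. So Proposition \ref{prop:uniform} applies to the families $\gamma_y$, for $y$ in a small closed interval about $0$.

Write $x=(x',x'')$, where $x'$ collects the coordinates with $\mfp_i=0$. Let $\gamma'$ be the corresponding part of $\gamma$. It is not degenerate, and the image of $\gamma'(v,\cdot)$ lies in no hyperplane for small $v$, including $v=0$. By Theorem \ref{thm:main}, $\mc M_{\gamma',\epsilon}$ is bounded on $L^p$ for small $\epsilon$ and large $p$. If there are no variables $x''$, we are done. If there are no variables $x'$, we read $\mc M_{\gamma',\epsilon}$ below as the identity.

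Let $a(\theta)\ge0$ be a bump function supported in $|\theta|\le\epsilon$ and positive at the origin. For large $j$, put
\[
\mc M_jf(x):=\sup_{2^{-j-1}\le|v|\le2^{-j}}\Big|\int f(x+\gamma(v,\theta))\,a(\theta)\,d\theta\Big| .
\]
Let $E_j$ be the Fourier multiplier with symbol $\chi(|\delta_{2^{-j}}\xi''|)$, and let $\Delta_j:=E_j-E_{j-1}$. Then $f=E_jf+\sum_{l\ge1}\Delta_{j+l}f$.

For $|v|\le2^{-j}$, the $i$-th coordinate of $\gamma$ is $O(2^{-j\mfp_i})$. Hence
\[
\sup_j\mc M_jE_jf\lesssim\mc M_{\gamma',\epsilon}M''f ,
\]
where $M''$ is the strong maximal operator in $x''$, and $\mc M_{\gamma',\epsilon}$ acts in $x'$. The right hand side is bounded on $L^p$ for large $p$.

On the spectrum of $\Delta_{j+l}f$ we have $|\delta_{2^{-j}}\xi|\gtrsim2^l$. Rescale by $\delta_y$ with $y=\pm2^{-j}$, and sum the estimate of Proposition \ref{prop:uniform} over dyadic $\lambda\gtrsim2^l$. This gives $\|\mc M_j\Delta_{j+l}f\|_p\lesssim2^{-\eta l}\|\Delta_{j+l}f\|_p$, uniformly in $j$. By interpolation between $L^2$ and $L^\infty$, we have $\sum_j\|\Delta_jf\|_p^p\lesssim\|f\|_p^p$. Therefore
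\[
\Big\|\sup_j\mc M_j\Delta_{j+l}f\Big\|_p\le\Big(\sum_j\|\mc M_j\Delta_{j+l}f\|_p^p\Big)^{1/p}\lesssim2^{-\eta l}\|f\|_p .
\]
Summing over $l$, and decreasing $\epsilon$, we obtain (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The set $S_0$ lies in no hyperplane. So all $\mfp_i$ vanish, $\gamma_0(v,\theta)=\gamma(0,\theta)$, and (a) fails for both $\gamma$ and $\gamma_0$. If (b) held for either family, then Lemma \ref{lem:linear} would show that $\theta\mapsto\Pi\gamma(0,\theta)$ has rank at most one everywhere. Some projection of $S_0$ to a plane would then have measure zero, against the hypothesis. Now apply Theorem \ref{thm:max}.
\end{proof}

\begin{thebibliography}{CCG+26}

\bibitem[ACSS]{ACSS} D. Agostini, T. \"O. \c{C}elik, J. Struwe and B. Sturmfels, \emph{Theta surfaces}, arXiv:2001.11385.

\bibitem[BGHS]{BGHS} D. Beltran, S. Guo, J. Hickman and A. Seeger, \emph{Sharp $L^p$ bounds for the helical maximal function}, Amer. J. Math. 147 (2025).

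\bibitem[BCT06]{BCT06} J. Bennett, A. Carbery and T. Tao, \emph{On the multilinear restriction and Kakeya conjectures}, Acta Math. 196 (2006).

\bibitem[Bou86]{Bou86} J. Bourgain, \emph{Averages in the plane over convex curves and maximal operators}, J. Analyse Math. 47 (1986).

\bibitem[BDG16]{BDG16} J. Bourgain, C. Demeter and L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. 184 (2016).

\bibitem[BG11]{BG11} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. 21 (2011).

\bibitem[CCG+26]{CCG+26} A. Chang, M. Chen, S. Guo, M. Shen, T. Yang and J. Zahl, \emph{On planar Nikodym-type sets}, arXiv:2609.39217.

\bibitem[CC19]{CC19} A. Chang and M. Cs\"ornyei, \emph{The Kakeya needle problem and the existence of Besicovitch and Nikodym sets for rectifiable sets}, Proc. London Math. Soc. 118 (2019).

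\bibitem[CGG+24]{CGG+24} M. Chen, S. Gan, S. Guo, J. Hickman, M. Iliopoulou and J. Wright, \emph{Oscillatory integral operators and variable Schr\"odinger propagators: beyond the universal estimates}, arXiv:2407.06980.

\bibitem[CG24]{CG24} M. Chen and S. Guo, \emph{The dichotomy of Nikodym sets and local smoothing estimates for wave equations}, arXiv:2402.15476.

\bibitem[DM96]{DM96} L. van den Dries and C. Miller, \emph{Geometric categories and o-minimal structures}, Duke Math. J. 84 (1996).

\bibitem[Fal86]{Fal86} K. J. Falconer, \emph{Sets with prescribed projections and Nikodym sets}, Proc. London Math. Soc. 53 (1986).

\bibitem[GMO]{GMO} S. Gan, D. Maldague and C. Oh, \emph{Sharp local smoothing estimates for curve averages}, arXiv:2507.09696.

\bibitem[GOS]{GOS} S. Gan, C. Oh and J. Shin, \emph{Sharp helical maximal estimates in all dimensions}, arXiv:2610.37250.

\bibitem[Gut15]{Gut15} L. Guth, \emph{A short proof of the multilinear Kakeya inequality}, Math. Proc. Cambridge Philos. Soc. 158 (2015).

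\bibitem[KLO22]{KLO22} H. Ko, S. Lee and S. Oh, \emph{Maximal estimates for averages over space curves}, Invent. Math. 228 (2022).

\bibitem[KLO23]{KLO23} H. Ko, S. Lee and S. Oh, \emph{Sharp smoothing properties of averages over curves}, Forum Math. Pi 11 (2023).

\bibitem[Mar87]{Mar87} J. M. Marstrand, \emph{Packing circles in the plane}, Proc. London Math. Soc. 55 (1987).

\bibitem[MSS92]{MSS92} G. Mockenhaupt, A. Seeger and C. D. Sogge, \emph{Wave front sets, local smoothing and Bourgain's circular maximal theorem}, Ann. of Math. 136 (1992).

\bibitem[Oh25]{Oh25} S. Oh, \emph{Maximal estimates for averages over degenerate hypersurfaces}, arXiv:2501.00858.

\bibitem[PP]{PP} J. V. Pereira and L. Pirio, \emph{An invitation to web geometry}, arXiv:1107.0595.

\bibitem[PS07]{PS07} M. Pramanik and A. Seeger, \emph{$L^p$ regularity of averages over curves and bounds for associated maximal operators}, Amer. J. Math. 129 (2007).

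\bibitem[Sog91]{Sog91} C. D. Sogge, \emph{Propagation of singularities and maximal functions in the plane}, Invent. Math. 104 (1991).

\bibitem[Zah23]{Zah23} J. Zahl, \emph{On maximal functions associated to families of curves in the plane}, arXiv:2307.05894.

\end{thebibliography}

\end{document}
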